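\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cent}{\mathfrak z}
\newcommand{\kk}{\kappa}
\newcommand{\pd}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
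\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathsf T}
\newcommand{\D}{\mathrm D}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tZ}{\widetilde Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cdet}{cdet}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{Spherical modules over affine $\gl_{m|n}$ at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a Langlands dual description of the derived category of spherical modules over the affine Lie superalgebra $\widehat{\gl}_{m|n}$, $m\neq n$, at the critical level. The dual object is the stack of monodromy-free operators $D+\alpha\pd^{-1}\beta$ on the punctured disc. Its bounded derived category of coherent sheaves is equivalent to the thick subcategory generated by Weyl modules and their Hecke translates, and the whole derived category of spherical modules embeds into its ind-coherent sheaves. This extends the theorem of E.~Frenkel and D.~Gaitsgory on spherical modules to these superalgebras.
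\end{abstract}

\maketitle

\section{Introduction}

Write $V^{\kk_c}(\g)$ for the universal affine vertex superalgebra of a Lie superalgebra $\g$ at the critical level. If $\g$ is a reductive Lie algebra, its Langlands duality rests on two theorems. B.~Feigin and E.~Frenkel \cite{FF} identified the center with functions on opers on the disc. E.~Frenkel and D.~Gaitsgory \cite{FG3} identified the spherical modules, those integrable over the arc group, with quasi-coherent sheaves on monodromy-free opers on the punctured disc. A factorizable form of the second theorem, the fundamental local equivalence at the critical level, underlies the proof of the geometric Langlands conjecture \cite{GLC}.

For Lie superalgebras, earlier work concerns the first theorem. A.~Molev and E.~Ragoucy \cite{MR} obtained central elements for $\gl_{m|n}$ from a Berezinian. The center was determined for $\gl_{1|1}$ in \cite{MM,A}, for $\gl_{2|1}$ by D.~Adamovi\'c and S.~Nakatsuka \cite{AN}, and for $\gl_{m|1}$ by Adamovi\'c, Feigin and Nakatsuka \cite{AFN} in terms of pseudo-differential operators. The last paper proposes to relate spherical modules to sheaves on such operators. The nearest categorical results are the critical-level dualities for subregular $\W$-algebras \cite{CDS} and the Gaiotto equivalences for finite-dimensional representations of degenerate and quantum supergroups \cite{BFGT,BFT,TY}.

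We solve this problem for $\gl_{m|n}$ with $m\ne n$. By symmetry assume $m>n\geq1$. Let $\KL$ be the category of spherical modules at the critical level. Let $\KL^c\subset\D^b(\KL)$ be the smallest thick subcategory that contains the Weyl modules and is stable under the two minuscule Hecke functors $\T^\pm$ of $\GL_n$. On the dual side, take a monic differential operator $D$ of order $m-n$, a row $\alpha$ and a column $\beta$ of length $n$, all with Laurent series coefficients. They define an operator $D+\alpha\pd^{-1}\beta$ and a linear system of rank $m$:
\begin{equation}\label{system}
Dy+\alpha w=0,\qquad w'=\beta y .
\end{equation}
Let $Z$ be the ind-scheme of triples $(D,\alpha,\beta)$ for which \eqref{system} has a fundamental solution in Laurent series, divided by $\GL_n$. This stack carries a tautological bundle $\cE$ of rank $n$.

\begin{thm}[Theorem \ref{main}/Corollary \ref{all}]\hspace{0mm}\\
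\textup{(1)} There is an equivalence
\[
\KL^c\simeq\D^b\Coh(Z),
\]
linear over the modes of the center. It takes Weyl modules to sheaves, the vacuum module to the structure sheaf of the locus of regular triples, and $\T^\pm$ to the tensor products with $\cE$ and $\cE^*$.\\
\textup{(2)} It extends to a fully faithful functor $\D(\KL)\hookrightarrow\IndCoh(Z)$.
\end{thm}

\noindent
No typicality assumption is made: every extension group between spherical modules is computed on $Z$. We do not assert that the equivalence respects the standard $t$-structures. The triples above are the opers attached to the hook partition $[m-n,1^n]$, in accordance with the conjecture of \cite{AN}. The operators themselves are familiar from the rational reductions of the KP hierarchy \cite{Kr}.

The proof has three parts. First we construct a central element $\Delta$ whose inversion turns $V^{\kk_c}(\gl_{m|n})$ into the even affine vertex algebra tensored with free fermions. This is a chiral analogue of M.~Gorelik's equivalence for strongly typical blocks \cite{G}, and it also determines the center. Next, a quantum Hamiltonian reduction glues the resulting copies of the Frenkel--Gaitsgory equivalence over the locus $\Delta(t)\ne0$. The idea of decomposing this reduction under $\widehat\gl_n$ at level $1-n$ is suggested by the conjectures of \cite{CDS}. The complement of the locus has infinite codimension, so Weyl modules and coherent sheaves are both determined by their restrictions to it. Finally, we stratify $Z$ by Darboux transformations, in the spirit of \cite{HMVY}, and show that Weyl modules generate. The strata are labelled by highest weights for the mixed Borel subalgebra, as are the relevant orbits in \cite{BFT,TY}.

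Our stratification needs $m>n$, and we leave the remaining case open.

\begin{conj}
The Main Theorem holds for $\gl_{n|n}$, with $D=1$.
\end{conj}

\section{Affine vertex superalgebras}

\subsection{Spherical modules}
Put $r=m-n$ and $\g=\gl_{m|n}=\g_{-1}\oplus\g_0\oplus\g_1$, where $\g_1$ is spanned by the $e_{i,m+a}$. Let $K=\GL_n$, $\fk=\gl_n$ and $G=\GL_m\times K$. The critical level $\kk_c$ is $-\frac12$ times the Killing form. Set $V=V^{\kk_c}(\g)$, and let $V_0$ be the affine vertex algebra of $\g_0$ at its own critical level. Their centers are $\cent$ and $\cent_0$. We write the field of a central element as $z(t)=\sum z_kt^k$ and call the $z_k$ its modes. Derived categories carry their usual dg enhancements.

The category $\KL$ consists of the smooth $\widehat\g$-modules of level $\kk_c$ on which $\g_0[[t]]$ integrates to $G[[t]]$. We forget the parity, which can be recovered from $-1\in K$. A \emph{Weyl module} $V^M$ is induced from a finite-dimensional smooth integrable $\g[t]$-module $M$. Weyl modules are finitely presented and generate $\KL$. Each has a finite filtration whose quotients are induced from simple $\g$-modules.

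Let $\sigma$ be the spectral flow along $e_{m+1,m+1}$. It does not change the action of central fields, since $\h[t]$ kills $\cent$. The twists $Y^{\sigma^{\pm1}}$ of $Y\in\KL$ are integrable over parahoric subgroups of $G[[t]]$ with quotient $\mathbb P^{n-1}$. Let $\Gamma$ be the Zuckerman functor of $K$-integrable vectors. Then $R^i\Gamma=H^i(\fk,\mathfrak l;\cO(K)\otimes-)$ with $\mathfrak l=\gl_1\oplus\gl_{n-1}$, and $R\Gamma$ commutes with tensoring by $K$-modules. The \emph{Hecke functors} are
\[
\T^\pm Y=R\Gamma(Y^{\sigma^{\pm1}})[n-1].
\]
They are the convolutions with the two minuscule orbits $\mathbb P^{n-1}$ in the affine Grassmannian of $K$. They are mutually adjoint, have finite amplitude, and commute with filtered colimits and with the modes of $\cent$. For these standard facts see \cite{KV} and \cite[\S\S20--22]{FG1}.

\subsection{The even case}
Put $E_{ab}=-e_{m+b,m+a}$. By \cite{FF,CM}, $\cent_0$ is the algebra of differential polynomials in the coefficients of
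\[
P=\cdet(\pd+e_{ij}[-1])_{i,j\le m},\qquad Q=\cdet(\pd+E_{ab}[-1])_{a,b\le n}.
\]

\begin{theorem}[\cite{FG2,FG3}]\label{FG}
The Drinfeld--Sokolov reduction of a spherical $\widehat\gl_n$-module of critical level is concentrated in degree zero. It gives an equivalence, linear over the center, with the quasi-coherent sheaves on the ind-scheme of operators $Q$ having a fundamental solution in Laurent series. This ind-scheme is a disjoint union of formal thickenings of affine spaces $\mathrm{Op}^\nu$, for $\nu$ dominant. The Weyl module of highest weight $\nu$ goes to $\cO(\mathrm{Op}^\nu)$, whose Hilbert series is
$h_\nu=(q;q)_\infty^{-n}\prod_{\theta>0}(1-q^{(\nu+\rho,\theta)})$.
\end{theorem}

The same holds for $\gl_m$ and $P$, and hence for the category $\KL_0$ of spherical $V_0$-modules.

Let $\KL_1$ be the category of spherical $\widehat\fk$-modules of level $\kk_1=\kk_c(\fk)+\tr$, and let $V_1^\xi\in\KL_1$ be induced from the simple $K$-module $L_\xi$. For $H\in\KL_1$ put $\overline H=H/t^{-1}\fk[t^{-1}]H$. Let $\cF_n$ be the $bc$-system on fields $\phi_a,\phi_a^*$ ($a\le n$), on which $E_{ab}$ acts by $\phi_a\phi_b^*$. Let $L_{\xi_1}$ be the representation spanned by the $\phi_a$.

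\begin{lemma}\label{levelone}\hspace{0mm}\\
\textup{(1)} $\KL_1$ is semisimple with simple objects $V_1^\xi$. Thus $\overline H=\bigoplus_\xi L_\xi\otimes\Hom(V_1^\xi,H)$.\\
\textup{(2)} Under Theorem \ref{FG}, the functor $Y\mapsto\Hom(V_1^\xi,Y\otimes\cF_n)$ is the tensor product with a vector bundle of rank $\dim L_\xi$.\\
\textup{(3)} If $Y$ is the vacuum module and $\xi=\xi_1$, this space is free over the center on the classes of $\phi,\dots,\pd^{n-1}\phi$, and $Q\phi=0$ in it.
\end{lemma}

\begin{proof}
(1) In the Jantzen sum formula \cite{GK} for $V_1^\xi$, a root $\theta+j\delta$ with $j\ge1$ contributes when $l=(\xi+\rho,\theta)+j>0$. It contributes the Weyl character of weight $\xi-l\theta$ in degree $jl$. The involution $(\theta,j,l)\mapsto(-\theta,l,j)$ reflects $\xi+\rho-l\theta$ in $\theta$, so the terms cancel. Hence the $V_1^\xi$ are simple and equal to their contragredients. An extension of one by another splits if the lowest conformal weight of the quotient is at most that of the submodule. It splits in the other case by duality.

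(2) By (1) the functor is exact. It is linear and preserves colimits, so on each affine closed subscheme it is the tensor product with a flat module. The character of $\cF_n$ is $(q;q)_\infty^{-n}\sum_{\zeta\in\Z^n}q^{|\zeta|^2/2}e^\zeta$. By Weyl's formula the flat module on $\mathrm{Op}^\nu$ has Hilbert series
\[
(q;q)_\infty^{-n}\sum_{x\in S_n}(-1)^xq^{|\xi+\rho-x(\nu+\rho)|^2/2}=q^{\mathrm{const}}\chi_\xi(q^{-\nu-\rho})\,h_\nu .
\]
It is graded and bounded below, hence free of rank $\dim L_\xi$. By flatness it remains free on nilpotent thickenings.

(3) We have $\overline{Y\otimes\cF_n}=\cF_n$, the class of $u\otimes x$ being $S(u)x$, where $S$ is the antipode. In $\cF_n$ one has $\sum_bE_{ba}[-1]\phi_b=\pd\phi_a$. So the Manin matrix $\pd-E^t[-1]$ kills the column $\phi$, and by Cramer's rule \cite{CFR} so does its column determinant. This determinant is obtained from $Q$ by applying the automorphism $E\mapsto-E^t$ to the coefficients. On the center this automorphism agrees with $S$. Indeed, the anti-automorphism $E\mapsto E^t$ preserves the center, which is the centralizer of the quadratic element \cite{R}, and it does not change the Harish-Chandra projection. Hence $Q\phi=0$.

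The generic operator $Q$ is irreducible, so $\phi,\dots,\pd^{n-1}\phi$ are linearly independent over the center. They form a basis by the Hilbert series in (2).
\end{proof}

\section{Opers}

\subsection{The stack $Z$}
Let $B$ be the algebra of differential polynomials in $\alpha$, $\beta$ and the coefficients of $D$. Put
\[
\cL=D+\alpha\pd^{-1}\beta,\qquad \Delta=\Wr(\alpha)\Wr(\beta)\in B^K,
\]
where $\Wr$ is the Wronskian. By the first fundamental theorem of invariant theory, the coefficients of $\cL$ generate $B^K$ as a differential algebra. Let $\cA$ be the polynomial ring on symbols $z_k$, for $k\in\Z$ and $z$ in a basis of $B^K$.

An $R$-point of $\tZ$ is a triple $(y,\beta,w)$ over $R((t))$, with $y$ a row of length $m$ and $w$ an $n\times m$ matrix. We require that $w'=\beta y$ and that the matrix $g$ with rows $y,y',\dots,y^{(r-1)},w_1,\dots,w_n$ be invertible. Then $D$ and $\alpha$ are determined by \eqref{system}, and $Z=\tZ/G$. Let $\tZ^N$ be the affine scheme on which $g$ and $g^{-1}$ have poles of order at most $N$, and put $Z^N=\tZ^N/G$. The locus of regular triples is $Z^0$. Let $I_N$ be the kernel of $\cA\to\cO(\tZ^N)$, and let $\cE$ be the bundle of rank $n$ of which the modes of $\alpha$ are sections.

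\begin{lemma}\label{basic}\hspace{0mm}\\
\textup{(1)} For large $l$, there is an equivariant isomorphism $\tZ^N\simeq X\times\mathbb A^\infty$, where $X$ is affine of finite type and $\mathbb A^\infty$ records the coefficients of order $\ge l$ of $y$ and $\beta$.\\
\textup{(2)} $\cA/I_N=\cO(\tZ^N)^G$.\\
\textup{(3)} $\GL_m$ acts freely on $\tZ^N$, and $G$ acts freely where $\Delta(t)\neq0$.\\
\textup{(4)} We have $\Wr(y)=\pm\Wr(\alpha)\det g$. The locus in $Z$ on which $\Wr(\alpha)$ is invertible in $R((t))$ is the ind-scheme of pairs of monic operators $(P,Q)$ of orders $m,n$ having fundamental solutions. On it $\cL=Q^{-1}P$, $Py=0$ and $Q\alpha=0$.
\end{lemma}

\begin{proof}
(1) The column $\beta$ occurs in $g'g^{-1}$, so its poles are bounded. Change $y,\beta$ in high order and keep the constant term of $w$. This does not affect the residue of $\beta y$, and it changes $g$ only in high order, so it preserves the bound on $g^{-1}$. On the slice $X$, the series $g^{-1}$ is determined polynomially by $g$ and a finite truncation of $g^{-1}$.

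(2) The $\GL_m$-invariants are generated by the entries of the products $g_i(g^{-1})_j$ of Laurent coefficients. The matrix $g^{(k)}g^{-1}$ has entries in $B$. Its coefficients are the finite sums $\sum_{i+j=s}i(i-1)\cdots(i-k+1)g_i(g^{-1})_j$. By Vandermonde's determinant, each $g_i(g^{-1})_j$ is a combination of modes of $B$. The same argument expresses the $K$-invariants $\alpha_i\beta_j$ through modes of the $\alpha\beta^{(k)}$.

(3) The matrix $g$ is invertible, and $\Delta(t)\ne0$ forces the entries of $\beta$ to be linearly independent.

(4) Let $Q$ be the monic operator killing $\alpha$. Then $P=Q\cL$ is a differential operator. Conversely, $Q^{-1}P=D+\alpha\pd^{-1}\beta$ for unique $D,\beta$. Differentiating $Dy=-\alpha w$ up to $n-1$ times expresses $(y,\dots,y^{(m-1)})$ as $Cg$, with $C$ block triangular and $\det C=\pm\Wr(\alpha)$. When $C$ is invertible it transforms \eqref{system} into $Py=0$.
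\end{proof}

By (1), the finitely presented equivariant sheaves on the $\tZ^N$ form an abelian category $\Coh(Z)$. Each of them is pulled back from some $X$. Let $\cQ$ be the abelian category of ind-objects of $\Coh(Z)$, and let $\IndCoh(Z)$ be the ind-completion of $\D^b\Coh(Z)$.

Throughout, $f$ denotes a nonempty finite product of distinct modes $\Delta_k$. For an abelian category $\mathcal X$ on which $\cA$ acts, we use the following full subcategories:
\begin{itemize}
\item $\mathcal X_f$, where $f$ is invertible;
\item $\mathcal X^{\ge e}$, where the $\Delta_j$ with $j<e$ are locally nilpotent;
\item the \emph{stratum} $\mathcal X^{(e)}\subset\mathcal X^{\ge e}$, where in addition $\Delta_e$ is invertible.
\end{itemize}
On a stratum the series $\Delta(t)$ is invertible. A free action of a reductive group on an affine scheme is a principal bundle. So by (2) and (3), \emph{$\cQ_f$ is the category of $\cA_f$-modules in which every element is killed by some $I_N$.}

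For a bounded complex $Y$ in $\mathcal X$, consider the local cohomology complex
\[
\mathsf L_l(Y)=Y\otimes\bigotimes_{|k|\le l}(\cA\to\cA_{\Delta_k}).
\]
We call $Y$ \emph{deep} if, for each $i$, $\mathsf L_l(Y)\in\D^{\ge i}$ for all large $l$.

\begin{lemma}\label{deepZ}
In the fibres of $\tZ^N\to X$, the codimension of $\{\Delta_k=0,\ |k|\le l\}$ tends to infinity with $l$, uniformly. Hence every coherent sheaf is deep.
\end{lemma}

\begin{proof}
The valuation of $\det g$ is bounded on $\tZ^N$. So on this set $\Wr(y)$ or $\Wr(\beta)$ vanishes to an order that grows with $l$. Then the same is true of some nontrivial linear combination of the $y_i$ or of the $\beta_a$. In a fibre, vanishing to order $l'$ imposes at least $l'-\mathrm{const}$ conditions. The depth at a point of a sheaf pulled back from $X$ is at least the codimension of that point in its fibre.
\end{proof}

\subsection{Stratification}
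Order the indices as $1,m+1,2,m+2,\dots,n,m+n,n+1,\dots,m$, and let $s_j=\pm1$ be the parity of the $j$-th one. This order defines the \emph{mixed} Borel subalgebra. We write weights $\mu\in\Z^{m+n}$ in this order. Then $\mu\le\lambda$ means that each partial sum of $\mu$ is at most that of $\lambda$, with equal totals. Put
\[
d_1=-\mu_1,\qquad d_j=-\mu_{j-1}-\mu_j\ \ (2\le j\le 2n+1),\qquad d_j=\mu_{j-1}-\mu_j\ \ (j>2n+1).
\]
Call $\mu$ \emph{dominant} if
\begin{equation}\label{dominant}
d_j\le d_{j+1}\ \ (2\le j\le2n),\text{ with equality only if }d_{j+1}=0;\qquad d_j\ge0\ \ (j>2n+1).
\end{equation}
A simple root of $\g_0$ becomes simple for $\g$ after at most one odd reflection, and \eqref{dominant} lists the resulting $\mathfrak{sl}_2$-conditions. So the dominant weights are the highest weights of the finite-dimensional simple modules $L(\mu)$; compare \cite{BFT,TY}.

There are only finitely many dominant $\mu$ with a given total and with $\mu_1$ and $\mu_1+\mu_2$ bounded above. Indeed, the total is the sum of the $n$ numbers $\mu_{2j-1}+\mu_{2j}\le\mu_1+\mu_2$ and of the last $r\geq1$ coordinates. The coordinates with $s_j=1$ decrease from $\mu_1$, so all these numbers are bounded on both sides.

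The \emph{even Darboux step}, with pivot $y_1$, replaces $(y,\beta,w)$ by
\[
\tilde y_i=(y_i/y_1)',\qquad\tilde\beta_a=-w_{a1},\qquad\tilde w_{ai}=w_{ai}-w_{a1}y_i/y_1\qquad(i\ge2).
\]
The \emph{odd step}, with pivot $\beta_1$, is its transpose. These steps preserve the equation $w'=\beta y$ and lower $m$, respectively $n$, by one. Substitution in \eqref{system} gives $\cL=y_1\tilde\cL\pd y_1^{-1}$, respectively $\cL=\beta_1^{-1}\tilde\cL\pd^{-1}\beta_1$. (When the two sizes agree, $D=1$ and $g=w$.) To undo a step one needs only the pivot and a primitive of $\tilde y$, respectively $\tilde\beta$.

Perform steps of parities $s_1,s_2,\dots$. Let $p_j$ be the pivots and put $x_j=\prod_{i\le j}p_i^{s_i}$. Then
\begin{equation}\label{miura}
\cL=(\pd+s_{m+n}a_{m+n})^{s_{m+n}}\cdots(\pd+s_1a_1)^{s_1},\qquad a_j=-s_jx_j'/x_j .
\end{equation}
Suppose that $k$ of the first $j$ signs are positive and $l$ are negative. Let $\tau_j$ be the minor of $g$ on the first $k$ columns and the rows $w_1,\dots,w_l,y,\dots,y^{(k-l-1)}$. Under row and column operations such a minor acquires the factor $\pm y_1^{k-l}$ in an even step and $\pm\beta_1^{l-k}$ in an odd step. This gives $\tau_j=\pm\prod_{i\le j}x_i^{s_i}$. Therefore the following three systems of conditions are equivalent:
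\[
\val p_j=d_j,\qquad\operatorname{res}a_j=\mu_j,\qquad\val\tau_j=-(\mu_1+\dots+\mu_j).
\]

Let $u^{(j)}$ be the vector, $y$ or $\beta$, whose first entry is $p_j$. With this entry omitted on the left, the definitions give
\begin{equation}\label{integrate}
(u^{(j)}/p_j)'=-(u^{(j+2)})'/p_{j+1}\ \ (j<2n),\qquad(u^{(j)}/p_j)'=u^{(j+1)}\ \ (j>2n),
\end{equation}
while $u^{(2n)}$ has only one entry. Put $A_j=u^{(j)}_2/p_j$, and for $j<2n$ put $A^*_j=A_j+p_{j+2}/p_{j+1}$. The substitutions $u_1^{(j)}\mapsto u_1^{(j)}+cu_2^{(j)}$ come from the simple root subgroups of $G$ opposite to the Borel subgroup that rescales the $\tau_j$. Such a substitution has the following effect on the minors:
\begin{equation}\label{root}
\tau_j\mapsto(1+cA_j)\tau_j,\qquad\tau_{j+1}\mapsto(1+cA_j^*)\tau_{j+1}\ \text{ if }j<2n,
\end{equation}
and it fixes the others.

For a geometric point $z$ of $\tZ$, define $\mu(z)$ by
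\[
-(\mu_1+\dots+\mu_j)=\min_{h\in G}\val\tau_j(hz).
\]
The minimum is finite because the rows of $g$ are independent. Let $Z_\mu$ be the reduced locus $\mu(z)=\mu$. The union of the $Z_\mu$ with $\mu\le\lambda$ is closed, and it is cut out in each $Z^N$ by finitely many equations. For any $\mu$, let $\fp_\mu\subset\cA$ be the prime ideal of relations among the modes of \eqref{miura} for generic $a_j\in\mu_jt^{-1}+\C[[t]]$.

\begin{proposition}\label{strata}\hspace{0mm}\\
\textup{(1)} $\mu(z)$ is dominant. In particular, $Z^N$ meets only finitely many $Z_\mu$.\\
\textup{(2)} For dominant $\mu$, the locus $Z_\mu$ lies in some $Z^N$ and is smooth and irreducible. Its generic point maps to $\fp_\mu$.\\
\textup{(3)} If $\fp_\mu$ is the image of a point of $Z$ with $\Delta(t)\ne0$, then $\mu$ is dominant.
\end{proposition}

\begin{proof}
(1) Replace $z$ by a generic translate, so that all the minima are attained at $h=1$. By \eqref{root}, $A_j$ and $A_j^*$ are regular. Hence $d_{j+2}\ge d_{j+1}$ for $j<2n$. By \eqref{integrate}, the series $p'_{j+2}/p_{j+1}$ for $j<2n$ and $p_{j+1}$ for $j>2n$ are regular. This gives the rest of \eqref{dominant}.

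(2) Let $\cM_\mu\subset\tZ$ be the scheme on which $p_j\in t^{d_j}R[[t]]^\times$ for all $j$. Choose such pivots arbitrarily and undo the steps, starting from the last. By \eqref{dominant} and descending induction, the right-hand sides in \eqref{integrate} are regular and $u^{(j)}\in p_jR[[t]]$. So every integration is possible. Thus $\cM_\mu$ is the product of the spaces of pivots with an affine space of constants, and it lies in some $\tZ^N$.

The series $A_j$ and $A_j^*$ are regular on $\cM_\mu$. By \eqref{root}, its closure is stable under the Borel subgroup and the opposite simple root subgroups, hence under $G$. It follows that $\mu(z)=\mu$ on $\cM_\mu$. So $\cM_\mu$ is open in the preimage of $Z_\mu$, and its translates cover that preimage.

(3) Let $k$ be an algebraically closed field over which the generic $a_j$ are defined, and choose corresponding pivots in $k((t))$. Undo the steps over $k((t))[\log t]$, where integration is always possible. The resulting triple has the same operator $\cL$ as a point of $\tZ(k)$ with $\Delta(t)\ne0$. The operator determines $D$ and the tensor $\sum_a\alpha_a\otimes_k\beta_a$, which has rank $n$. So the two triples differ by an element of $G(k)$, and no logarithm occurred. Hence $p'_{j+2}/p_{j+1}$ ($j<2n$) and $p_{j+1}$ ($j>2n$) have no residue. For generic pivots this forces them to be regular, which is \eqref{dominant}.
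\end{proof}

\section{Wakimoto realization}

\subsection{The center}
Let $\fb=\h\oplus\fn_+$ be the Borel subalgebra defined by any ordering of the indices. The Wakimoto realization \cite{F,IK} is an embedding $V\to\mathcal D(N_+)\otimes\pi$. Here $\mathcal D(N_+)$ is the free field algebra of chiral differential operators on $N_+$, and $\pi$ is the algebra of differential polynomials in the $a_j$.

By \cite{MR}, the coefficients of the Berezinian
\[
\cL_V=\operatorname{Ber}\big(\pd\,\delta_{ij}+(-1)^{\bar\imath}e_{ij}[-1]\big)
\]
are central. The Wakimoto realization maps $\cent$ into $\pi$ by the Harish-Chandra projection along the left ideal generated by $t^{-1}\fn_-[t^{-1}]$; see \cite{F} and \cite[Lemma 5.2]{AN}. By \cite[Proposition 3.6]{HM}, $\cL_V$ is the product of the principal quasi-minors, raised to the powers $s_j$, for any ordering of the indices. For the reversed ordering each quasi-minor projects to its diagonal entry. Thus \emph{the image of $\cL_V$ is the product in \eqref{miura}}, formed with the signs of the chosen ordering.

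We also use the parabolic realizations $\rho_\pm\colon V\hookrightarrow V_0\otimes\cF$, where $\cF$ is the $bc$-system on fields $b_{ia},c_{ia}$ ($i\le m$, $a\le n$). Under $\rho_+$ we have $e_{i,m+a}\mapsto b_{ia}$, and $\g_0$ acts diagonally. For $\rho_-$ the roles of $\g_{\pm1}$ are exchanged.

\begin{lemma}\label{resultant}
There is a nonzero $\Delta_V\in\cent$ of conformal weight $mn$ such that $\rho_+$ induces
\[
V[\Delta_V^{-1}]\simeq V_0[\Delta_V^{-1}]\otimes\cF .
\]
Its PBW symbol has degree $mn$. Modulo odd variables, it is a nonzero multiple of the resultant of the characteristic polynomials of the two blocks.
\end{lemma}

\begin{proof}
Let $v=\prod_{i,a}e_{m+a,i}[-1]\mathbf 1$. It is killed by $t\g_0[t]$ and $t^2\g_1[t]$, and $\g_0$ acts on it by a character. By its weight, $e_{i,m+a}[1]v$ is a multiple of the product with the factor $e_{m+a,i}[-1]$ removed. Applying that factor, we find
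\[
e_{m+a,i}[-1]\,e_{i,m+a}[1]\,v=\big(e_{ii}+e_{m+a,m+a}+\kk_c(e_{i,m+a},e_{m+a,i})\big)v=\big((m-n)+(n-m)\big)v=0 .
\]
So $t\g_1[t]$ kills $v$, and $\rho_+(v)$ contains no derivative of any $c_{ia}$. Comparing charges gives $\rho_+(v)=\Delta_V\otimes\prod c_{ia}$ with $0\ne\Delta_V\in V_0$. Since $\g_0[t]$ acts on $v$ and on $\prod c_{ia}$ by the same character, $\Delta_V\in\cent_0$.

Applying zero modes of the $b_{ia}$ shows that $\Delta_V$ and $\Delta_Vc_{ia}$ lie in $\rho_+(V)$. After inverting $\Delta_V$, the image therefore contains $\cF$, and then also $V_0$. Finally $\Delta_V=\pm\prod e_{i,m+a}[0]\,v$. Modulo odd variables its symbol is the determinant of the bracket $\g_1\times\g_{-1}\to\g_0$, which is the resultant.
\end{proof}

The next statement is known for $n=1$ \cite{AN,AFN}. We need it for all $n$.

\begin{proposition}\label{center}
There is an isomorphism $\cent\simeq B^K$ which takes $\cL_V$ to $\cL$ and $\Delta_V$ to a nonzero multiple of $\Delta$.
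\end{proposition}

\begin{proof}
By Lemma \ref{resultant} and its mirror image, $\rho_\pm(\cent)\subset\cent_0$. The formula for the image of $\cL_V$ gives $\rho_+(\cL_V)=Q^{-1}P$ and $\rho_-(\cL_V)=PQ^{-1}$. As in Lemma \ref{basic}(4), the equation $\cL=Q^{-1}P$ identifies $\cent_0$ with $B[\Wr(\alpha)^{-1}]^K$. Taking adjoints, $\cL=PQ^{-1}$ identifies it with $B[\Wr(\beta)^{-1}]^K$.

We obtain two embeddings of $\cent$ into the fraction field of $B^K$. They agree on the subalgebra generated by $\cL_V$, which both map onto $B^K$. So they agree, and
\[
B^K\subset\cent\subset B[\Wr(\alpha)^{-1}]^K\cap B[\Wr(\beta)^{-1}]^K=B^K .
\]
The element $\Wr(\alpha)'/\Wr(\alpha)$ of $\cent_0$ lies in $\cent[\Delta_V^{-1}]$. Hence the irreducible polynomial $\Wr(\alpha)$ divides $\Delta_V$. Since $\alpha$ and $\beta$ have weight $(r+1)/2$, each Wronskian has weight $mn/2$. The quotient is thus a semi-invariant with the character and weight of $\Wr(\beta)$. By the first fundamental theorem it is proportional to $\Wr(\beta)$.
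\end{proof}

We now identify $\Delta_V$ with $\Delta$, and let $\cA$ act on $\KL$. An object of a stratum is a module over $V[\Delta^{-1}]$, and every smooth $\cF$-module is a sum of copies of $\cF$. Hence Lemma \ref{resultant}, Theorem \ref{FG} and Lemma \ref{basic}(4) give $\cA$-linear equivalences
\begin{equation}\label{stratum}
\KL^{(e)}\xleftarrow{\ -\otimes\cF\ }\KL_0^{(e)}\xrightarrow{\ \simeq\ }\cQ^{(e)} .
\end{equation}

\subsection{Weyl modules}

\begin{lemma}\label{deepV}
Weyl modules are deep, and $\Delta_0$ is injective on them.
\end{lemma}

\begin{proof}
Pass to the associated graded of $V^M$ for the PBW filtration, and then for the number of odd variables. The result is free over the polynomial ring $S(t^{-1}\g_0[t^{-1}])$. For $k\ge0$ the mode $\Delta_k$ acts on it by $\pd^k\mathsf R/k!$, where $\mathsf R$ is the resultant, of degree $d=mn$. This proves the second claim.

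Choose a linear coordinate $x$ in which $\mathsf R$ is monic. Order monomials by preferring a smaller sum of squares of the orders of derivatives, and then a higher degree in the derivatives of $x$. The initial term of $\pd^{dk}\mathsf R$ is $(\pd^kx)^d$. So the ideal $(\mathsf R,\dots,\pd^l\mathsf R)$ has height greater than $l/d$. The Koszul cohomology of any powers of $\Delta_0,\dots,\Delta_l$ on $V^M$ therefore vanishes in degrees at most $l/d$. The same then holds for $\mathsf L_l(V^M)$.
\end{proof}

\begin{lemma}\label{support}
Every Weyl module is killed by some $I_N$.
\end{lemma}

\begin{proof}
Suppose that $t^l\g[t]$ kills $M$, with $l\ge1$. Then $V^M$ is a quotient of the module $Y$ induced from the restriction of $M$ to $\g_0[t]+t^l\g_{\pm1}[t]$. Twist this restriction by $\epsilon$ times the trace of $\gl_m$. We obtain a deformation $Y_\epsilon$ of $Y$, free over $\C[\epsilon]$.

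Over the algebraic closure $\mathbb F$ of $\C(\epsilon)$, it has a finite filtration by Weyl modules with simple tops. On each of these, $\Delta_j$ lowers the degree for $j<-mn$ and so vanishes. The mode $\Delta_{-mn}$ acts by a polynomial in $\epsilon$, which has degree $mn$ by Lemma \ref{resultant}. Thus $\Delta(t)$ is invertible, and $Y_\epsilon\otimes\mathbb F=Y_0\otimes\cF$. The $V_0$-module $Y_0$ becomes spherical after shifting the zero modes $e_{ii}[0]$, $i\le m$, by $-\epsilon$.

Define a family $\tZ^N_\epsilon$ over $\C[\epsilon]$ like $\tZ^N$, but with $y$ and $w$ in $t^{-\epsilon}R((t))$. The proof of Lemma \ref{basic}(2) shows that $\cA[\epsilon]\to\cO(\tZ^N_\epsilon)^G$ is onto. So its kernel $I_{N,\epsilon}$ specializes onto $I_N$ at $\epsilon=0$. By Theorem \ref{FG} and Lemma \ref{basic}(4), the finitely generated module $Y_\epsilon\otimes\mathbb F$ is killed by $I_{N,\epsilon}$ for some $N$. Then so is $Y_\epsilon$. Set $\epsilon=0$.
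\end{proof}

\begin{lemma}\label{primes}
For dominant $\lambda$, the module $V^{L(\lambda)}$ has a submodule $V'$ such that $V^{L(\lambda)}/V'$ is a nonzero torsion-free $\cA/\fp_\lambda$-module. Every prime ideal which is the annihilator of a vector in some $V'_f$ equals $\fp_\mu$ for some $\mu<\lambda$.
\end{lemma}

\begin{proof}
Take the mixed Borel subalgebra and put $L=L(\lambda)$. In the Wakimoto realization, the part of a current $x$ that involves $\pi$ is the $\h$-component of $\operatorname{Ad}(n^{-1})x$, $n\in N_+$. Replacing it by the whole $\fb_-$-component creates no new double contraction. This gives a homomorphism $V\to\mathcal D(N_+)\otimes V^0(\fb_-)$; compare \cite[\S\S10--11]{FG1}. Let $U$ be the $\widehat\fb_-$-module induced from $L$. The map $L\to\cO(N_+)\otimes L$, $v\mapsto n^{-1}v$, is $\g[t]$-linear, so it induces $V^L\to\mathcal D(N_+)\otimes U$.

Let $U^k\subset U$ be the sum of the weight spaces $U_\mu$ with $\operatorname{ht}(\lambda-\mu)\ge k$, and choose $k$ so that $L\cap U^k=0$. We claim that $V^L\to\mathcal D(N_+)\otimes U/U^k$ is injective. Pass to the associated graded and divide the target by $t^{-1}\fn_-[t^{-1}]$. The map becomes pullback along the jets of $N_+\times\fb_-\to\g$, tensored with an invertible matrix on $L$. This morphism is \'etale at the regular points of $\h$, which proves the claim.

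The target has a finite filtration with quotients $\mathcal D(N_+)\otimes U_\mu$, $\mu\le\lambda$, on which $\cent$ acts through $\pi$. Each $U_\mu$ has an exhaustive increasing filtration by degree, whose quotients are sums of copies of $\cO(\mu t^{-1}+\h[[t]])$. These are torsion-free over $\cA/\fp_\mu$, and $U_\lambda$ is a single copy. Let $V'$ be the kernel of the map to $\mathcal D(N_+)\otimes U_\lambda$. A submodule $\cA_f/\fp$ of $V'_f$ meets a first step of these filtrations. The intersection embeds into one of the quotients, so $\fp=\fp_\mu$.
\end{proof}

\section{Quantum Hamiltonian reduction}

\subsection{The functor $\Phi$}
Let $\fn$ be spanned by the $e_{ij}$ with $i<m$ and $i<j\le m+n$. Give it the character equal to $1$ on $e_{i,i+1}$ for $i<m$, and zero on the other basis vectors. This is the reduction datum for the principal nilpotent of $\gl_m$ and the good grading $\operatorname{diag}(m-1,\dots,1,0\,|\,0,\dots,0)$. Let $C(Y)=Y\otimes\Lambda$ be the BRST complex, with ghosts $\varphi,\varphi^*$. Let $H^i(Y)$ be its cohomology, and put $H=H^0$ and $\W=H(V)$.

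By \cite[Theorem 4.1]{KW}, $H^i(V)=0$ for $i\neq0$, and $\W$ is freely generated, with $\gr\W$ the functions on jets of the Slodowy slice. The tensor decomposition of the complex and the spectral sequence used there apply with coefficients in $M$. They give $H^i(V^M)=0$ for $i\ne0$ and $\gr H(V^M)=\gr\W\otimes M$. In particular $H(V^M)$ is finitely generated over $\W$.

The currents of $\fk$, corrected by ghosts, are closed. Their level is $\kk_c(\fk)+m\tr-(m-1)\tr=\kk_1$. Hence $H(Y)\in\KL_1$, and we put
\[
\Phi_\xi(Y)=\Hom(V_1^\xi,H(Y)),\qquad\Phi(Y)=\Phi_0(Y)=H(Y)^{\fk[t]} .
\]
The corrected currents $e_{m,m+a}$ are also closed. We denote their classes by $\phi_a\in\W$.

Suppose that $Y=Y_0\otimes\cF$. The odd part of $\fn$ contributes the Koszul differential $d'$ given by $\sum_{i<m}\varphi^*_{i,m+a}b_{ia}$. For $i<j\le m$, the current $e_{ij}$ acts on $\cF$ and the ghosts of the odd part by $[d',\iota_{ij}]$, where $\iota_{ij}=\pm\sum_a\varphi_{i,m+a}c_{ja}$. The $\iota_{ij}$ supercommute and transform like the $e_{ij}$. So conjugation by the exponential of the locally nilpotent zero mode of $\sum\varphi^*_{ij}\iota_{ij}$ removes this action from the differential. We obtain
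\begin{equation}\label{split}
C(Y_0\otimes\cF)\simeq C_m(Y_0)\otimes\cF_n\otimes(\text{Koszul complex of }d'),
\end{equation}
where $C_m$ is the Drinfeld--Sokolov complex of $\gl_m$. The last factor has cohomology $\C$. The factor $\cF_n$ is generated by $\phi_a$ and $\phi_a^*=c_{ma}$, and $\widehat\fk$ acts diagonally on the cohomology.

\begin{proposition}\label{exact}
On $\KL_f$ we have $H^i=0$ for $i\ne0$. The functor $\Phi\colon\KL_f\to\cQ_f$ is exact and faithful, and it is an equivalence on each stratum.
\end{proposition}

\begin{proof}
By Lemma \ref{support}, $\Phi$ takes values in $\cQ_f$. On a stratum the claims follow from \eqref{stratum}, \eqref{split}, Theorem \ref{FG} and Lemma \ref{levelone}(2).

Every finitely generated object of $\KL_f$ lies in some $\KL_f^{\ge e}$, and this category is zero for large $e$. We argue by descending induction on $e$. For $Y\in\KL_f^{\ge e}$, the localization $Y_{\Delta_e}$ lies in the stratum $e$. The kernel and cokernel of $Y\to Y_{\Delta_e}$ lie in $\KL_f^{\ge e+1}$. Hence $H^i(Y)=0$ for $i\ne0,1$, and $H^1$ is right exact on $\KL_f^{\ge e}$.

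This category is generated by the zeroth cohomologies $Y$ of the Koszul complexes $\mathcal K$ of $V^M_f$, taken for powers of the finitely many $\Delta_j$, $j<e$, that act nontrivially. The reduction of $\mathcal K$ lies in degrees $\le0$, since that of $V^M$ lies in degree zero. The reduction of $\tau_{<0}\mathcal K$ also lies in degrees $\le0$, by the bound just proved. Hence $H^1(Y)=0$, and the vanishing follows.

Exactness of $\Phi$ now follows from Lemma \ref{levelone}(1). If $\Phi(Y)=0$, the same induction shows that $Y=0$.
\end{proof}

Let $v\in\Phi(Y)$ and $x\in\W$. Since $\fk[t]$ kills $v$, the normal ordering formula shows that
\begin{equation}\label{coinv}
\text{the class of }x(t)v\text{ in }\overline{H(Y)}((t))\text{ depends only on the class of }x\text{ in }\overline\W .
\end{equation}
The resulting map is $K$-equivariant, and it is compatible with $\pd$ and with multiplication by $\cent$.

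\begin{lemma}\label{fg}
We have $\Phi(V)=\cent$. For $Y\in\KL_f$ we have $H(Y)=\W\cdot\Phi(Y)$, and $\Phi(Y)$ is finitely generated if $Y$ is.
\end{lemma}

\begin{proof}
The symbol of $\Delta$ in $\gr\W$ is, modulo odd variables, the restriction of the resultant to the slice. This is nonzero, so $\Delta$ is not a zero divisor in $\W$. Thus $\Phi(V)$ embeds into $\Phi(V[\Delta^{-1}])$, which equals $\cent[\Delta^{-1}]$ by \eqref{split} and Lemma \ref{levelone}(2).

Let $c\in\Phi(V)$ and write $z=\Delta^kc\in\cent$. Multiplication by $z$ is zero on $\Phi(V_f/\Delta^kV_f)$. By faithfulness it is zero on $V_f/\Delta^kV_f$, for every $f$. By Lemma \ref{deepV}, $V/\Delta^kV$ embeds into the product of these localizations. Hence $z\in\Delta^kV$, and $c\in\cent$.

For the other claims we may take $Y=V^M_f$. Suppose that $H'=H(Y)/\W\cdot\Phi(Y)$ is nonzero. Let $e$ be minimal such that $\Delta_e$ is not locally nilpotent on $H'$. Then $H'_{\Delta_e}$ is a nonzero module over $\W[\Delta^{-1}]=H(V[\Delta^{-1}])$. By \eqref{split} it has the form $Y'\otimes\cF_n$, with $Y'$ a spherical $\widehat\fk$-module of critical level. By Lemma \ref{levelone}(2) it has nonzero $\fk[t]$-invariants. But $H'$ has none, by semisimplicity. So $H'=0$.

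Since $H(V^M)$ is finitely generated, $H(Y)=\W\cdot F$ for a finitely generated $\cA_f$-submodule $F\subset\Phi(Y)$. The space $\W\cdot F$ is spanned by the coefficients of the series $x(t)v$ with $v\in F$. By \eqref{coinv} and $\Phi(V)=\cent$, its $\fk[t]$-invariants are exactly $F$. Hence $\Phi(Y)=F$.
\end{proof}

\begin{theorem}\label{local}
The functor $\Phi\colon\KL_f\to\cQ_f$ is an equivalence.
\end{theorem}

\begin{proof}
It suffices to treat $\KL_f^{\ge e}\to\cQ_f^{\ge e}$, by descending induction on $e$. Put $h=\Delta_e$. By induction and Proposition \ref{exact}, $\Phi$ is an equivalence on $h$-torsion objects and on $h$-local objects.

Let $\Psi$ be the right adjoint of $\Phi$. It preserves local objects and objects killed by $h^k$. By Lemma \ref{fg} it commutes with directed unions, so it preserves torsion objects. Hence the unit $Y\to\Psi\Phi Y$ is an isomorphism for local $Y$ and for torsion $Y$. By left exactness it is an isomorphism for torsion-free $Y=\ker(Y_h\to Y_h/Y)$, and then for all $Y$ by the five lemma. Thus $\Phi$ is fully faithful, and its image is closed under kernels and colimits.

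A finitely presented object $F$ of $\cQ_f^{\ge e}$ comes from a scheme of finite type, so its $h$-torsion is bounded. If $F'$ is its torsion-free quotient, then for large $k$
\begin{equation}\label{AR}
F=F/h^kF\times_{F'/h^kF'}F' .
\end{equation}
All three terms lie in the image of $\Phi$, hence so does $F$. Such objects give all the others as filtered colimits.
\end{proof}

\subsection{Hecke functors}

\begin{proposition}\label{hecke}
The functors $\T^\pm$ are $t$-exact on $\D^b(\KL_f)$. Under $\Phi$ they correspond, in some order, to the tensor products with $\cE$ and $\cE^*$. These identifications are compatible with further localization.
\end{proposition}

\begin{proof}
Let $Y\in\KL_f$, and write $\sigma$ for either $\sigma$ or $\sigma^{-1}$.

\emph{Step 1: the cohomology of $C(Y^\sigma)$ is $H(Y)^\sigma$, in degree zero.} We compare $C(Y^\sigma)=Y^\sigma\otimes\Lambda$ with $C(Y)^\sigma=Y^\sigma\otimes\Lambda^\sigma$. One of $\Lambda,\Lambda^\sigma$ is the top local cohomology of the other with respect to $m-1$ modes of the even ghosts $\varphi^*_{i,m+1}$. The \v Cech complex therefore gives a natural isomorphism on cohomology, linear over $\widehat\fk$ and $\cA$, once we know that inverting any of these modes makes the complex acyclic.

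By the induction in Proposition \ref{exact}, it suffices to check this for $Y=Y_0\otimes\cF$. The conjugation giving \eqref{split} applies to the localized ghost modules too. After it, the inverted mode is the commutator of the differential with a mode of $c_{i1}$. It is both invertible and null-homotopic, so the complex is acyclic. Since $\cF^\sigma\simeq\cF$, formula \eqref{split} also shows that there is no shift of degree.

\emph{Step 2: $\Phi\T^\pm\simeq\Phi_\xi$, where $L_\xi$ is $L_{\xi_1}$ for one sign and its dual for the other.} The functor $R\Gamma$ has finite amplitude and commutes with tensoring by $\Lambda$. Step 1 and Proposition \ref{exact} then give $H(R^i\Gamma Y^\sigma)=R^i\Gamma(H(Y)^\sigma)$. By adjunction and semisimplicity,
\[
\Phi(R^i\Gamma Y^\sigma)=H^i(\fk[t],\mathfrak l;H(Y)^\sigma).
\]
Use the Hochschild--Serre filtration for the parahoric subalgebra of $\fk[t]$. Undoing $\sigma$ turns this subalgebra into the opposite parahoric. It also twists by the character obtained by pairing the coweight with $\kk_1$, which gives $\cO(1-n)$ on $\mathbb P^{n-1}$. By Bott's theorem, the $j$-th graded piece is
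\[
H^{\bullet-j}\big(\fk[t],\fk;\ H^\bullet(\mathbb P^{n-1},\Lambda^jT(1-n))\otimes H(Y)\big),
\]
where $T$ is the tangent bundle. Now $\Lambda^jT(1-n)=\Omega^{n-1-j}(1)$ is acyclic unless $j=n-1$. In that case its cohomology is the standard representation or its dual, in degree zero. By Lemma \ref{levelone}(1), only $i=n-1$ contributes. This proves the claim and the $t$-exactness.

\emph{Step 3: $\Phi_{\xi_1}\simeq\cE\otimes\Phi$.} By \eqref{coinv}, the fields $\phi_a$ define a natural map $\gamma(t)\colon\Phi(Y)\to\Phi_{\xi_1}(Y)((t))$. Suppose first that $Y$ lies in a stratum. Then $Q\gamma=0$ by Lemma \ref{levelone}(3), and $\alpha$ is a fundamental solution of $Q$. So there is a unique linear map
\begin{equation}\label{alpha}
\cE\otimes\Phi(Y)\to\Phi_{\xi_1}(Y),\qquad\alpha(t)\otimes v\mapsto\gamma(t)v .
\end{equation}
It is onto by Lemma \ref{fg}, \eqref{coinv} and Lemma \ref{levelone}(3). It is bijective since, by Lemma \ref{levelone}(2), both functors are given by vector bundles of rank $n$.

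In general, the modes of $\alpha$ generate $\cE$ where $f\ne0$. By \eqref{AR}, a finitely presented $Y$ embeds into a finite sum of objects of strata. As $\Phi_{\xi_1}$ is exact, every relation among the modes of $\alpha$ holds among those of $\gamma$. So \eqref{alpha} is defined for all $Y$. It is an isomorphism by induction on the strata and the five lemma.

This identifies one of the Hecke functors with $\cE\otimes-$. The other is its adjoint.
\end{proof}

\section{Spherical modules of affine $\gl_{m|n}$}

\subsection{Extension across $\Delta(t)=0$}
For $\mathcal X=\KL$ or $\cQ$, put $\widehat\D(\mathcal X)=\lim_f\D^+(\mathcal X_f)$, the limit being taken over the localization functors. Theorem \ref{local} gives
\begin{equation}\label{limit}
\widehat\D(\KL)\simeq\widehat\D(\cQ).
\end{equation}

\begin{lemma}\label{hartogs}
The functors $\KL^c\to\widehat\D(\KL)$ and $\D^b\Coh(Z)\to\widehat\D(\cQ)$ are fully faithful.
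\end{lemma}

\begin{proof}
Deep complexes form a thick subcategory. It is stable under $\T^\pm$, which commute with $\mathsf L_l$ and have finite amplitude. By Lemmas \ref{deepZ} and \ref{deepV}, both categories consist of deep complexes. Also, $\D^b\Coh(Z)$ is a full subcategory of $\D^+(\cQ)$.

The complex of morphisms from $X$ to $Y$ in the limit is $\lim_fR\Hom(X,Y_f)$. The fibre of the map to it from $R\Hom(X,Y)$ is $\lim_lR\Hom(X,\mathsf L_lY)$. If $X$ is bounded and $Y$ is deep, these complexes begin in degrees tending to infinity. So the fibre is zero.
\end{proof}

\begin{lemma}\label{coherent}
Under \eqref{limit}, $V^M$ corresponds to a coherent sheaf $F_M$ on $Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{support}, the $\Phi(V^M_f)$ glue to a sheaf $F^\circ$ on the open subset $U=\{\Delta(t)\ne0\}$ of some $Z^N$. It is locally finitely presented, because $V^M$ is finitely presented and Theorem \ref{local} holds. Let $j_l\colon U_l\to Z^N$ be the union of the sets $\{\Delta_k\ne0\}$ with $|k|\le l$. Since $V^M$ is deep, there is $l_0$ such that $F^\circ=j_{l*}j_l^*F^\circ$ on $U$ for all $l\ge l_0$. In particular, the associated points of $F^\circ$ lie in $U_{l_0}$, and they are finite in number.

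By Lemma \ref{deepZ}, for large $l$ the complement of $U_l$ has codimension at least two in the closure of each of these points. Descend $U_l$ and $j_l^*F^\circ$ to a scheme $X$ as in Lemma \ref{basic}(1). Grothendieck's finiteness theorem \cite[5.11.4]{EGA} shows that $F_M=j_{l*}j_l^*F^\circ$ is coherent.
\end{proof}

\subsection{Generation}

\begin{proposition}\label{generation}
The sheaves $F_M\otimes\cE^{\otimes a}\otimes(\cE^*)^{\otimes b}$ generate $\D^b\Coh(Z)$ as a thick subcategory.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the thick subcategory they generate. It is stable under tensoring by representations of $K$. We show by induction on the dominant weight $\lambda$ that $\mathcal T$ contains every coherent sheaf on the reduced closure $\overline Z_\lambda$. This suffices: by Proposition \ref{strata}, any coherent sheaf is killed by a finite product of the ideals $\mathcal I_\mu$ of such closures. For the same reason, the induction hypothesis says that $\mathcal T$ contains all sheaves supported on $Z_{<\lambda}=\bigcup_{\mu<\lambda}Z_\mu$.

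Put $F=F_{L(\lambda)}$. By Lemma \ref{deepZ}, the associated points of any coherent sheaf lie in $\{\Delta(t)\ne0\}$. There $\mathcal I_\lambda F$ corresponds to $\fp_\lambda V^{L(\lambda)}$, which lies in the submodule $V'$ of Lemma \ref{primes}. By that lemma and Proposition \ref{strata}, the associated points of $\mathcal I_\lambda F$ are generic points of loci $Z_\mu$ with $\mu<\lambda$. Hence $\mathcal I_\lambda F\in\mathcal T$, and so $F'=F/\mathcal I_\lambda F\in\mathcal T$. The quotient by $V'$ shows that the support of $F'$ is all of $\overline Z_\lambda$.

We may now work on a scheme $X$ of finite type from which $\overline Z_\lambda$, $Z_\lambda$, $F'$ and any given sheaf are pulled back. The quotient of $\D^b\Coh(\overline Z_\lambda)$ by the complexes supported on $Z_{<\lambda}$ is $\D^b\Coh(Z_\lambda)$. By Lemma \ref{basic}(3) and Proposition \ref{strata}(2), $Z_\lambda$ is the quotient by $K$ of a smooth quasi-affine scheme $S$. So this category consists of the compact objects in the derived category of equivariant quasi-coherent sheaves on $S$.

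Let $\mathcal G$ be an equivariant complex on $S$ that is right orthogonal to $F'\otimes L_\xi$ for all $\xi$. Then $(F')^\vee\otimes^L\mathcal G$ has no global cohomology on $S$, so it is zero. Since $F'$ is perfect with full support, $\mathcal G=0$. By \cite{N}, the $F'\otimes L_\xi$ generate $\D^b\Coh(Z_\lambda)$ as a thick subcategory. This completes the induction.
\end{proof}

\begin{theorem}\label{main}
The equivalence \eqref{limit} restricts to an $\cA$-linear equivalence
\[
\KL^c\simeq\D^b\Coh(Z).
\]
It takes $V^M$ to $F_M$ and $V$ to $\cO_{Z^0}$, and it takes the two Hecke functors to $\cE\otimes-$ and $\cE^*\otimes-$.
\end{theorem}

\begin{proof}
Both categories are idempotent complete, so by Lemma \ref{hartogs} they are thick subcategories of the two sides of \eqref{limit}. A $t$-exact functor on a bounded derived category is determined by its restriction to the heart. Hence Proposition \ref{hecke} identifies the Hecke functors. By Lemma \ref{coherent}, the Hecke translates of Weyl modules then correspond to the sheaves in Proposition \ref{generation}, and these two families generate the two categories. Finally, $\Phi(V)=B^K=\cO(\tZ^0)^G$ by Lemma \ref{fg} and Proposition \ref{center}, which identifies the image of $V$.
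\end{proof}

\begin{corollary}\label{all}
The functor $\Xi\colon Y\mapsto R\Hom(-,Y)|_{\KL^c}$ is a fully faithful embedding
\[
\D(\KL)\hookrightarrow\operatorname{Ind}(\KL^c)\simeq\IndCoh(Z).
\]
\end{corollary}

\begin{proof}
The left adjoint of $\Xi$ takes an ind-object to its colimit. We must therefore show that $\operatorname{colim}H^i(X)\to H^i(Y)$ is bijective, where the filtered colimit runs over the maps $X\to Y$ with $X\in\KL^c$. Represent $Y$ by a K-injective complex.

Every cycle of $Y$ generates a finite-dimensional $\g[t]$-module $M$, so it is in the image of a map $V^M[-i]\to Y$. This gives surjectivity. Suppose that a cycle $x$ of $X$ maps to a boundary $d\eta$. The pair $(x,\eta)$ generates a finite-dimensional module $M$. It gives a map $V^M[-i]\to X$ which hits $x$ and whose composite with $X\to Y$ is null-homotopic. So $X\to Y$ factors through the cone of this map. The cone lies in $\KL^c$, and the class of $x$ vanishes in it.
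\end{proof}

\end{document}
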